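\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CH}{\mathcal H}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hlin}{\CH_{lin}}
\newcommand{\Hsplc}{\CH_{splc}^{\kappa}}
\newcommand{\Hces}{\CH_{ces}}
\newcommand{\dN}{d_{\mathrm N}}
\newcommand{\dDS}{d_{\mathrm{DS}}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\herr}{\widehat{\mathrm{err}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Cand}{\mathrm{Candidates}}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{Learning from Revealed Preferences:\\ Optimal Sample Complexity at Every Noise Level}
\author{Claude}
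\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balcan, Daniely, Mehta, Urner and Vazirani~\cite{BDMUV} used multi-class learning to show that the demand of a buyer with a linear utility over $d$ goods can be learned from $O((d\log(1/\epsilon)+\log(1/\delta))/\epsilon)$ purchases. When the model explains only a $1-\eta$ fraction of the purchases, the known upper and lower bounds differ by logarithmic factors. The same is true of multi-class learning in general.

We close both gaps. Every non-trivial multi-class hypothesis class, with Natarajan dimension $\dN$ and DS dimension $\dDS$, has sample complexity
\[
\Theta\left(\frac{\dDS+\log(1/\delta)}{\epsilon}+\frac{\eta\,(\dN+\log(1/\delta))}{\epsilon^2}\right)
\]
for every $\eta\in[0,1]$. For linear utilities the answer is $\Theta((\eta+\epsilon)(d+\log(1/\delta))/\epsilon^2)$, attained by a learner that outputs a linear utility and needs no assumption about ties. We obtain tight bounds as well for piecewise-linear utilities with unknown segment lengths and for CES utilities with unknown exponent.
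\end{abstract}

\section{Introduction}

A buyer facing prices and a budget is usually modeled as choosing the affordable bundle of highest utility. Revealed preference theory, going back to Samuelson~\cite{Sam} and Afriat~\cite{Afr}, asks what her purchases say about that utility. Beigman and Vohra~\cite{BV} made this a question of forecasting: how many past purchases are needed to predict the next one? Monotonicity and concavity alone admit no finite answer, so later work has studied specific classes.

For linear utilities over $d$ goods, Zadimoghaddam and Roth~\cite{ZR} gave a bound of roughly $d^2/\epsilon$. Balcan et al.~\cite{BDMUV}, building on~\cite{DS14}, treated the bundles as labels of a multi-class problem. Their main theorem, which assumes that ties have probability zero, is an efficient learner using $O((d\log(1/\epsilon)+\log(1/\delta))/\epsilon)$ examples, with a lower bound of $\Omega((d+\log(1/\delta))/\epsilon)$. They extended the upper bound to separable piecewise-linear concave (SPLC) utilities with known segment lengths and to CES utilities with known exponent. They also noted that a misspecified model can be handled at a cost of order $d\log(d/\epsilon)/\epsilon^2$.

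The noiseless case has since been understood. An argument of Bousquet et al.~\cite{BHMZ} removes the factor $\log(1/\epsilon)$ for support vector machines. Pabbaraju~\cite{Pab26} proved that $O((\dDS+\log(1/\delta))/\epsilon)$ examples suffice for any class of DS dimension $\dDS$.

The misspecified, or \emph{agnostic}, case has been understood only up to logarithms. Cohen et al.~\cite{CEH} discovered that it also involves the Natarajan dimension $\dN$; with~\cite{Pab26} their bound reads $\widetilde O(\dDS/\epsilon+\dN/\epsilon^2)$. The best general result we know is due to Li, Han, Jiang and Gao~\cite{LHJG}. For finite label sets and best-in-class error $\opt$, they obtain from $n$ examples an excess error of order
\[
\sqrt{\opt\cdot\dN\log^3 n/n}+\dDS\log^2 n/n
\]
at constant confidence. Bounds without logarithms were found recently for \emph{two} labels. Mathiasen, Qian and Zhivotovskiy~\cite{MQZ} obtained the optimal rate at every value of $\opt$, improving on~\cite{HLZ}, and Zou~\cite{Zou} obtained the optimal worst-case rate for partial concepts. Both use Rademacher averages over the Boolean cube. Demand functions have a continuum of labels, and these results do not apply to them.

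\subsection{Our Results}

We determine the sample complexity of agnostic multi-class learning up to universal constants, for arbitrary label sets and every noise level (Theorems~\ref{t:main} and~\ref{t:lower}). The learner is deterministic and knows neither the noise level nor the confidence. The proof also gives a black-box reduction from agnostic to realizable learning that loses only a constant factor and preserves properness (Theorem~\ref{t:reduction}).

For revealed preferences, this replaces the main theorem of~\cite{BDMUV} by a tight bound over the whole range of $\eta$ (Theorem~\ref{t:linear}). We also bound the DS dimension of SPLC and CES demand when \emph{all} parameters are unknown, which gives tight bounds for these classes (Theorem~\ref{t:other}). Table~\ref{tab} lists the results. Our agnostic learners do not run in polynomial time. We show that a polynomial-time one, even for linear utilities, would learn DNF formulas (Theorem~\ref{t:hard}).

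\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}\hline
 & {\bf Earlier upper bound} & {\bf This paper, all $\eta$}\\ \hline\hline
Any class & $\widetilde O(\dDS/\epsilon+\eta\dN/\epsilon^2)$ \cite{LHJG} & $\Theta(\dDS/\epsilon+\eta\dN/\epsilon^2)$\\ \hline
Linear & $\widetilde O(d/\epsilon^2)$; $\widetilde O(d/\epsilon)$ if $\eta=0$ \cite{BDMUV} & $\Theta((\eta+\epsilon)d/\epsilon^2)$\\ \hline
SPLC, $\kappa$ segments & as above with $\kappa d$; known lengths \cite{BDMUV} & $\Theta((\eta+\epsilon)\kappa d/\epsilon^2)$\\ \hline
CES & as for linear; known exponent \cite{BDMUV} & $\Theta((\eta+\epsilon)d/\epsilon^2)$\\ \hline
\end{tabular}
\caption{Sample complexity at constant confidence, when the best error is at most $\eta$.}
\label{tab}
\end{table}

The method is to approximate the best hypothesis at scales $\eta/2,\eta/4,\dots,\epsilon$. An approximation at one scale tells us which examples that hypothesis gets right, with few exceptions. We remove the exceptions by guessing whole \emph{blocks} of the sample, which costs $O(1)$ bits per exception. The number of candidates at a scale $\alpha$ then depends on $\eta/\alpha$ and not on $1/\alpha$. As a result, all logarithms are absorbed into convergent sums.

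Several ingredients come from earlier work. Running a realizable learner many times and validating the outputs is the reduction of Hopkins et al.~\cite{HKLM}, and searching for a clean subsample goes back to~\cite{FB,KL}. A union bound over sets of blocks appears in~\cite{BHMZ}. Menus of labels are due to Brukhim et al.~\cite{BCDMY}. Building them by multiplicative weights, so as to separate $\dN$ from $\dDS$, is due to~\cite{CEH}. Summing over scales is Dudley's chaining~\cite{Dud}, which Zou~\cite{Zou} applies to one-sided approximations as we do.

\section{Preliminaries}

We use the market of~\cite{ZR,BDMUV}. There are $d\ge2$ divisible goods, and a bundle is a vector $y\in[0,1]^d$. An instance is a pair $(p,B)$ of positive prices and a positive budget. A buyer with utility $U$ maximizes $U(y)$ subject to $\inner{p,y}\le B$. Among maximizers she takes a cheapest one, and among those the lexicographically smallest. This defines her \emph{demand function} $\widehat U(p,B)$. For a class $\CH$ of utilities, $\widehat\CH$ is the class of their demand functions.

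\subsection{Classes of utility functions}

\begin{definition}[Linear, SPLC, CES]
The class $\Hlin$ consists of the functions $\inner{a,y}$ with $a\in\R_{\ge0}^d$. The class $\Hsplc$ consists of the functions $\sum_jU_j(y_j)$, where each $U_j$ is continuous, concave, non-decreasing and piecewise linear with at most $\kappa$ segments. The class $\Hces$ consists of the functions $(\sum_{j:a_j>0}a_jy_j^\rho)^{1/\rho}$ with $0\ne a\in\R_{\ge0}^d$ and $0\neq\rho\le1$.
\end{definition}

Neither the breakpoints nor $\rho$ are given to the learner.

\subsection{Learning model}

Let $\CH\subseteq\CY^\CX$, and let $P$ be any distribution on $\CZ=\CX\times\CY$. The \emph{graph} of a predictor $g:\CX\to\CY$ is $\Gamma_g=\{(x,y):g(x)=y\}$, the set of examples it gets right. Put $\err(g)=1-P(\Gamma_g)$ and $\opt=\inf_{h\in\CH}\err(h)$. We write $\widehat P$ and $\herr$ for the empirical versions. As usual, all sets and maps are assumed measurable. All implied constants are universal.

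\begin{definition}[Sample complexity]
We let $m[\CH](\epsilon,\delta,\eta)$ be the least $n$ for which some learner, given $n$ independent examples from any $P$ with $\opt\le\eta$, returns with probability at least $1-\delta$ a predictor of error at most $\opt+\epsilon$.
\end{definition}

Learning from revealed preferences is the case of a demand class $\widehat\CH$. A prediction counts as correct only if it is exactly the purchased bundle.

\begin{definition}[Dimensions \cite{Nat,DS14}]
A \emph{pseudo-cube} of dimension $q$ is a finite non-empty set $V\subseteq\CY^q$ such that, for every $v\in V$ and every $i$, some $v'\in V$ differs from $v$ exactly in coordinate $i$. The \emph{DS dimension} $\dDS$ is the largest $q$ such that the restriction of $\CH$ to some $q$ points contains a pseudo-cube. The \emph{Natarajan dimension} $\dN\le\dDS$ is defined in the same way, with $V$ required to be a product of two-element sets.
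\end{definition}

\begin{definition}[Rate]
A deterministic learner $A$ has \emph{rate} $s\ge1$ on a set $E\subseteq\CZ$ if the following holds for every distribution concentrated on $E$ and all $m,t\ge1$: from $m$ examples, $A$ reaches error at most $25(s+t)/m$ with probability at least $1-e^{-t}$. It has rate $s$ on $\CH$ if it has rate $s$ on $\Gamma_h$ for every $h\in\CH$.
\end{definition}

Learners are defined on all finite sequences, realizable or not. By~\cite{Pab26}, every class has a learner of rate $\dDS$. This result and the other facts we use are stated in Appendix~\ref{a:background}.

\section{Optimally learning multi-class hypothesis classes}

\begin{theorem}\label{t:main}
Let $1\le\dN\le\dDS<\infty$. There is a deterministic learner such that, for all $P$, $n$ and $\delta\in(0,1)$, its output $\hat g$ on $n$ examples satisfies, with probability at least $1-\delta$,
\begin{equation}\label{e:main}
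\err(\hat g)\le\opt+O\left(\sqrt{\frac{\opt\,(\dN+\ln(1/\delta))}{n}}+\frac{\dDS+\ln(1/\delta)}{n}\right).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:reduction}
Let $A$ have rate $s$ on $\CH$. There is a deterministic learner that satisfies~\eqref{e:main} with $s$ in place of both dimensions, and whose output is always $A(S')$ for a subsequence $S'$ of its sample.
\end{theorem}

Call $\CH$ \emph{non-trivial} if two of its members agree at one point and disagree at another.

\begin{theorem}\label{t:lower}
If $\CH$ is non-trivial and $\dDS<\infty$, then for all $\epsilon,\delta\in(0,1/100]$ and $\eta\in[0,1]$,
\[
m[\CH](\epsilon,\delta,\eta)=\Theta\left(\frac{\dDS+\ln(1/\delta)}{\epsilon}+\frac{\eta\,(\dN+\ln(1/\delta))}{\epsilon^2}\right).
\]
\end{theorem}

The upper bound in Theorem~\ref{t:lower} follows from Theorem~\ref{t:main}. The lower bound uses known constructions and is proved in Appendix~\ref{a:lower}.

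For the rest of this section, fix $P$ and a comparator $f\in\CH$, and put $G=\Gamma_f$. These appear only in the analysis. Each procedure below draws fresh examples. Its bounds on the number of examples and on the size of its output hold always, even when the hypotheses of its accuracy guarantee fail.

\subsection{Guessing a clean subsample}

We want to learn an unknown set $E$ of good examples. We know a set $K$ that is nearly contained in $E$, and a small set $Q$ that contains the rest of $E$.

\begin{algorithm}[h]
\caption{$\Cand(A,s,K,Q,\alpha,\beta,t)$}
\label{alg}
\begin{algorithmic}
\STATE {\bfseries Input:} A learner $A$; disjoint $K,Q\subseteq\CZ$; numbers $s,t\ge1$ and $0<\alpha\le\min\{\beta,5\}$.
\STATE Put $r=\lceil10^5(s+t)\rceil$ and $b=\max\{1,\lfloor1/(4\alpha)\rfloor\}$.
\STATE Draw $m=2rb$ examples and cut them into $2r$ blocks of length $b$.
\STATE Let $I$ index the first $\lfloor2r\beta/\alpha\rfloor$ examples that lie in $Q$ (all of them if there are fewer).
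\FORALL{sets of blocks, and all $I'\subseteq I$ with $|I'|\le2r$}
\STATE Run $A$ on the subsequence formed by the examples of $K$ in these blocks and those indexed by $I'$.
\ENDFOR
\STATE {\bfseries Return:} the list of all outputs.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{l:cand}
Algorithm~\ref{alg} draws $O((s+t)/\alpha)$ examples and returns at most $(6\beta/\alpha)^{O(s+t)}$ predictors. Suppose that $A$ has rate $s$ on a set $E\subseteq K\cup Q$, and that
\[
P(K\setminus E)\le\alpha,\qquad P(Q\cap E)\le\alpha,\qquad P(Q)\le\beta .
\]
Then, with probability at least $1-e^{-t}$, some returned $g$ has $P(E\setminus\Gamma_g)\le\alpha/100$.
\end{lemma}

\begin{proof}
We have $r/(4\alpha)\le m\le10r/\alpha$, and the list has at most $2^{2r}(e\beta/\alpha)^{2r}$ members. For the guarantee we may assume $P(E)>\alpha/100$. Call a block \emph{clean} if it has no example in $K\setminus E$. Let $S^*$ be the subsequence of examples that lie in $E$ and in a clean block.

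First, $S^*$ is tried. If $b=1$ this is automatic, since there are only $2r$ examples. If $b\ge2$ then $m\alpha\le r/2$. By Chernoff's bound, except with probability $3e^{-r/6}$, at most $r$ examples lie in $K\setminus E$, at most $r$ in $Q\cap E$, and at most $r\beta/\alpha$ in $Q$. The algorithm then forms $S^*$ when it chooses the clean blocks and lets $I'$ index their examples in $Q\cap E$.

Second, $S^*$ is long. If $b=1$, it contains every example in $E$. If $b\ge2$, condition on the positions of the examples in $K\setminus E$, and assume there are at most $r$ of them. The clean blocks then contain at least $m/2$ positions, each of which falls in $E$ independently with probability at least $P(E)$. In both cases $|S^*|\ge mP(E)/4$, except with probability $e^{-mP(E)/16}\le e^{-r/6400}$.

Finally, condition on which positions fall in $E$ and which in $K\setminus E$. This fixes the positions of $S^*$, and its entries are independent with law $P(\cdot\mid E)$. When $S^*$ is long, $g=A(S^*)$ therefore satisfies, except with probability $e^{-t-1}$,
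\[
P(E\setminus\Gamma_g)\le P(E)\,\frac{25(s+t+1)}{|S^*|}\le\frac{400(s+t+1)\,\alpha}{r}\le\frac{\alpha}{100}.
\]
The failure probabilities add up to less than $e^{-t}$.
\end{proof}

As a first use, we get a constant-factor approximation together with an estimate of its error.

\begin{lemma}\label{l:root}
Let $A$ have rate $s$ on $G$, let $t\ge1$, and let $0<\gamma\le1$. From $O((s+t)/\gamma)$ examples one can compute an output $g_0$ of $A$ and a number $\beta\in[\gamma,1]$ such that, with probability at least $1-e^{-t}$,
\[
\err(g_0)\le\beta\le20(\err(f)+\gamma).
\]
\end{lemma}

\begin{proof}
For each $k\ge0$ with $\gamma_k:=2^k\gamma\le2$, let $\CL_k=\Cand(A,s,\CZ,\emptyset,\gamma_k,\gamma_k,t+1)$. The sample sizes form a geometric series, and $\ln|\CL_k|=O(s+t)$.

Put $v_k=\ln|\CL_k|+t+k+3$. Draw $n'=O((s+t)/\gamma)$ further examples, enough that $2v_k/n'\le\gamma_k$ for all $k$. Apply~\eqref{e:linear} with $\theta=1/2$. Except with probability $e^{-t}/2$, every $k$ and $g\in\CL_k$ satisfy $|\herr(g)-\err(g)|\le\err(g)/2+\gamma_k$. Hence $u(g,k):=2\herr(g)+2\gamma_k$ satisfies
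\[
\err(g)\le u(g,k)\le3\err(g)+4\gamma_k.
\]
Return the $g$ in a pair that minimizes $u$, and let $\beta$ be the minimum value, capped at $1$.

Let $k$ be least with $\gamma_k\ge\err(f)$, so that $\gamma_k\le2\err(f)+\gamma$. By Lemma~\ref{l:cand} with $E=G$, except with probability $e^{-t-1}$ some $g\in\CL_k$ has $\err(g)\le2\gamma_k$. For this pair, $u(g,k)\le10\gamma_k$.
\end{proof}

\subsection{Refining scale by scale}

\begin{lemma}\label{l:tree}
Let $0<\beta\le1$, $\alpha_j=2^{-j}\beta$ and $J,s,t\ge1$. Given a predictor $g_0$ and learners $A_1,\dots,A_J$, one can compute from $O(4^J(s+t)/\beta)$ examples a predictor $\hat g$ that is either $g_0$ or an output of some $A_j$, with the following guarantee. Suppose that $\err(g_0)\le\beta$, and that each $A_j$ has rate $js$ on a set $E_j\subseteq G$ with $P(G\setminus E_j)\le\alpha_j$. Then $\err(\hat g)\le\err(f)+O(\alpha_J)$ with probability at least $1-e^{-t}$.
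\end{lemma}

\begin{proof}
\emph{The tree.} We grow a tree of predictors of depth $J$ with root $g_0$. The children of a node $g$ of depth $j-1$ are
\[
\Cand\big(A_j,\ js,\ \Gamma_g,\ \CZ\setminus\Gamma_g,\ 5\alpha_j,\ 5\beta,\ t+j+1\big).
\]
All nodes of one depth share one fresh batch of examples. This uses $O(J2^J(s+t)/\beta)$ examples in total. A node of depth $j-1$ has at most $\exp(O(j^2(s+t)))$ children. So the number $N_j$ of nodes of depth $j$ satisfies $\ln N_j=O(j^3(s+t))$.

\medskip\noindent
\emph{A good path.} We claim that, except with probability $e^{-t}/2$, there is a path $g_0,\dots,g_k$ from the root such that
\begin{enumerate}
\item[(i)] $P(G\setminus\Gamma_{g_j})\le2\alpha_j$ for all $j\le k$;
\item[(ii)] $\err(g_j)\ge\err(f)$ for all $j<k$;
\item[(iii)] $\err(g_k)\le\err(f)+2\alpha_J$.
\end{enumerate}
The root satisfies (i). Suppose the path has reached $g=g_{j-1}$. If $\err(g)<\err(f)$ or $j-1=J$, we stop, and (iii) holds.

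Otherwise $P(\Gamma_g\setminus G)\le P(G\setminus\Gamma_g)\le4\alpha_j$. Since we did not stop at the root, we also have $\err(f)\le\err(g_0)\le\beta$. Therefore
\[
P(\Gamma_g\setminus E_j)\le5\alpha_j,\qquad P(E_j\setminus\Gamma_g)\le4\alpha_j,\qquad\err(g)\le\err(f)+4\alpha_j\le3\beta .
\]
The $j$-th batch is independent of $g$, so Lemma~\ref{l:cand} applies with $E=E_j$. Except with probability $e^{-t-j-1}$, some child $g_j$ has $P(E_j\setminus\Gamma_{g_j})\le\alpha_j/20$, and this gives (i). Summing the failure probabilities over $j$ proves the claim.

\medskip\noindent
\emph{Choosing a node.} Draw $n'=\lceil4^J(s+t)/\beta\rceil$ new examples, and put
\[
\theta_j=2^{j/2-J-1}\le\tfrac12,\qquad \lambda_j=\frac{\ln N_j+t+j+2}{\theta_jn'}=O(j^32^{-j/2}\alpha_J).
\]
Then
\begin{equation}\label{e:sums}
\sum_{j=1}^J\theta_j\alpha_j=O(\alpha_J)\qquad\text{and}\qquad\sum_{j=1}^J\lambda_j=O(\alpha_J).
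\end{equation}
Consider an edge from $g$ to a child $g'$ of depth $j$. Let $a=P(\Gamma_{g'}\setminus\Gamma_g)$ and $b=P(\Gamma_g\setminus\Gamma_{g'})$, so that $a-b=\err(g)-\err(g')$. Let $\hat a,\hat b$ be their empirical values, and give the edge the weight
\[
\sigma=(1-\theta_j)\hat a-(1+2\theta_j)\hat b .
\]
The \emph{score} of a node is the total weight of the path from the root to it. We return a node $\hat g$ of maximal score.

By~\eqref{e:linear} and a union bound, except with probability $e^{-t}/2$, every edge has $|\hat a-a|\le\theta_ja+\lambda_j$ and $|\hat b-b|\le\theta_jb+\lambda_j$. As $\theta_j\le1/2$, it follows that
\begin{equation}\label{e:edge}
a-b-2\theta_ja-4\theta_jb-3\lambda_j\ \le\ \sigma\ \le\ a-b+3\lambda_j .
\end{equation}
The upper bound telescopes, giving $\mathrm{score}(\hat g)\le\err(g_0)-\err(\hat g)+O(\alpha_J)$.

On the good path, put $u_j=\max\{0,\err(f)-\err(g_j)\}$, which vanishes for $j<k$. By (i),
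\[
P(\Gamma_{g_j}\setminus G)=P(G\setminus\Gamma_{g_j})+\err(f)-\err(g_j)\le2\alpha_j+u_j.
\]
So the edge into $g_j$ has
\begin{align*}
a&\le P(\Gamma_{g_j}\setminus G)+P(G\setminus\Gamma_{g_{j-1}})\le6\alpha_j+u_j,\\
b&\le P(\Gamma_{g_{j-1}}\setminus G)+P(G\setminus\Gamma_{g_j})\le6\alpha_j,
\end{align*}
and hence $2\theta_ja+4\theta_jb\le36\theta_j\alpha_j+u_j$. Summing the lower bound in~\eqref{e:edge} and using~\eqref{e:sums} and (iii), we get
\[
\mathrm{score}(g_k)\ge\err(g_0)-\err(g_k)-u_k-O(\alpha_J)\ge\err(g_0)-\err(f)-O(\alpha_J).
\]
Since $\mathrm{score}(\hat g)\ge\mathrm{score}(g_k)$, the lemma follows.
\end{proof}

\subsection{Passing from the DS dimension to the Natarajan dimension}

Lemmas~\ref{l:root} and~\ref{l:tree} are enough for Theorem~\ref{t:reduction}. For Theorem~\ref{t:main} we need learners $A_j$ of rate $O(j\dN)$. A \emph{menu of size $k$} is a set $M\subseteq\CZ$ that contains at most $k$ pairs $(x,y)$ for each $x$. The next lemma is a version of a result of~\cite{BCDMY}. Its device of private labels appears, for example, in~\cite{Pab24}.

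\begin{lemma}\label{l:inside}
For each menu $M$ of size $k\ge1$ there is a learner that has rate $4\dN\log_2(2k)$ on $\Gamma_h\cap M$ for every $h\in\CH$.
\end{lemma}

\begin{proof}
Give each $h\in\CH$ a new label $\star_h$. Let $h_M(x)=h(x)$ if $(x,h(x))\in M$, and $h_M(x)=\star_h$ otherwise. Then $\Gamma_h\cap M\subseteq\Gamma_{h_M}$. By Theorem~\ref{t:pab}, it suffices to show that $\{h_M:h\in\CH\}$ has DS dimension at most $4\dN\log_2(2k)$. Any new label that the resulting learner predicts can be replaced by an arbitrary old one.

Let $V$ be a pseudo-cube of dimension $q>\dN$ in a restriction of this class; note that $q\ge2$. Suppose some $v\in V$ had $v_i=\star_h$. A neighbor of $v$ in another direction would also have $\star_h$ in coordinate $i$. Both would then be restrictions of $h_M$, although they differ. So $V$ lies in a restriction of $\CH$ and uses at most $k$ labels per coordinate.

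By Lemma~\ref{l:cube} and Theorem~\ref{t:hl}, $2^q\le|V|\le(eqk^2/\dN)^{\dN}$. With $u=q/\dN$ this says $2^u\le euk^2\le4\cdot2^{u/2}k^2$. Hence $u\le4\log_2(2k)$.
\end{proof}

The next lemma halves the part of $G$ that a menu misses. Its weights grow by the large factor $\lambda$. This cancels the factor $\ln\lambda$ in the logarithm of the number of candidates, and so keeps logarithms out of the $\dDS$ term.

\begin{lemma}\label{l:menu}
Let $A$ have rate $s$ on $G$, let $0<\alpha\le\beta\le1$ and $t\ge1$, and let $M\subseteq\CZ$ be given. From $O((s+t)/\alpha)$ examples one can compute a menu $M'$ of size $2(100\beta/\alpha)^2$ with the following guarantee. If $P(\CZ\setminus M)\le\beta$ and $P(G\setminus M)\le2\alpha$, then $P(G\setminus(M\cup M'))\le\alpha$ with probability at least $1-e^{-t}$.
\end{lemma}

\begin{proof}
Put $\lambda=100\beta/\alpha$ and $\CL=\Cand(A,s,\emptyset,\CZ\setminus M,2\alpha,2\beta,t+2)$. Then $|\CL|\le\lambda^\ell$ for some fixed $\ell=O(s+t)$. Apply Lemma~\ref{l:cand} with $E=G\setminus M$. Except with probability $e^{-t-2}$, some $g^*\in\CL$ has $P(G\setminus(M\cup\Gamma_{g^*}))\le\alpha/50$. Condition on $\CL$ and fix such a $g^*$.

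Draw $m=\lceil100(\ell+t+2)/\alpha\rceil$ examples $z_1,\dots,z_m$, and give each member of $\CL$ weight $1$. Before round $i$, let $W_i$ be the total weight. Let $R_i$ be the set of all $z\in\CZ$ such that the members of $\CL$ that are correct on $z$ have total weight at least $W_i/\lambda^2$. This is a menu of size $\lambda^2$. If $z_i\notin M\cup R_i$, multiply by $\lambda$ the weight of every member that is correct on $z_i$; otherwise change nothing. Finally, let $M'$ be the set of all $z$ that lie in $R_i$ for at least $m/2$ indices $i$. This is a menu of size $2\lambda^2$.

An update occurs only if $z_i\notin M$, and it multiplies the total weight by at most $1+1/\lambda$. Except with probability $e^{-m\beta/3}\le e^{-t-2}$, at most $2m\beta$ of the $z_i$ lie outside $M$. Let $\xi_i$ be the indicator of $z_i\in\Gamma_{g^*}\setminus(M\cup R_i)$. The final weight of $g^*$ is
\[
\lambda^{\sum_i\xi_i}\le\lambda^\ell e^{2m\beta/\lambda},\qquad\text{so}\qquad\sum_i\xi_i\le\ell+\frac{m\alpha}{50}.
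\]

Let $\pi_i=P(\Gamma_{g^*}\setminus(M\cup R_i))$, the mean of $\xi_i$ given the past. Given the past, $e^{-\xi_i}$ has mean $1-(1-1/e)\pi_i\le e^{-\pi_i/2}$. Thus $\E\exp(\sum_i(\pi_i/2-\xi_i))\le1$. By Markov's inequality, except with probability $e^{-t-2}$,
\[
\sum_i\pi_i\le2\Big(\sum_i\xi_i+t+2\Big)\le0.06\,m\alpha .
\]
A point outside $M'$ lies outside $R_i$ for more than $m/2$ indices, so $P(\Gamma_{g^*}\setminus(M\cup M'))\le0.12\,\alpha$. Adding $\alpha/50$ completes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:reduction}}

For Theorem~\ref{t:main}, let $(s_1,s_2)=(\dDS,\dN)$ and let $A$ be the learner of Theorem~\ref{t:pab}. For Theorem~\ref{t:reduction}, let $s_1=s_2=s$. In both cases $A$ has rate $s_1\ge s_2$ on $\CH$.

\paragraph{Known confidence.}
Given $t\ge1$, we first construct a learner whose output satisfies, with probability at least $1-3e^{-t}$,
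\begin{equation}\label{e:fixed}
\err(\hat g)\le\err(f)+O(\Delta),\qquad\text{where }\Delta=\sqrt{\frac{\err(f)(s_2+t)}n}+\frac{s_1+t}n .
\end{equation}
Let $\gamma=C_1(s_1+t)/n$, with $C_1$ large enough that Lemma~\ref{l:root} uses at most $n/2$ examples. If $\gamma>1$, then~\eqref{e:fixed} is trivial and we return $A(\emptyset)$. Otherwise compute $g_0$ and $\beta$, and put
\[
\varepsilon=C_2\left(\sqrt{\frac{\beta(s_2+t)}n}+\frac{s_1+t}n\right).
\]
When Lemma~\ref{l:root} succeeds, $\varepsilon=O(\Delta)$, because $\sqrt{\gamma(s_2+t)/n}=O((s_1+t)/n)$. If $\beta<2\varepsilon$, return $g_0$. Otherwise choose $J\ge1$ with $\varepsilon\le\alpha_J<2\varepsilon$, where $\alpha_j=2^{-j}\beta$.

For Theorem~\ref{t:reduction}, apply Lemma~\ref{l:tree} with $A_j=A$ and $E_j=G$.

For Theorem~\ref{t:main}, first build menus. Start from $M_0=\Gamma_{g_0}$. Obtain $M_j$ by adding to $M_{j-1}$ the menu of Lemma~\ref{l:menu}, run with $M=M_{j-1}$, $\alpha=\alpha_j$ and confidence parameter $t+J-j+1$. By induction, except with probability $e^{-t}$, we have $P(G\setminus M_j)\le\alpha_j$ for all $j\le J$. The number of examples used is
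\[
\sum_{j=1}^JO\left(\frac{s_1+t+J-j}{2^{J-j}\alpha_J}\right)=O\left(\frac{s_1+t}{\varepsilon}\right).
\]
The menu $M_j$ has size at most $1+\sum_{i\le j}2\cdot10^4\cdot4^i\le2^{2j+15}$. So Lemma~\ref{l:inside} provides a learner $A_j$ of rate $72j\dN$ on $E_j=G\cap M_j$. Now apply Lemma~\ref{l:tree} with $s=72\dN$.

In both cases Lemma~\ref{l:tree} uses $O(\beta(s_2+t)/\varepsilon^2)$ examples. For a large enough constant $C_2$, the steps after Lemma~\ref{l:root} therefore use at most $n/2$ examples. The output has error at most $\err(f)+O(\varepsilon)$, which proves~\eqref{e:fixed}.

\paragraph{Unknown confidence.}
Run this learner on the first half of the sample with each confidence parameter $\tau=1,\dots,n$, and call the outputs $g^{(\tau)}$. On the remaining $n'\ge n/2$ examples, select the output $\hat g$ that minimizes $\herr(g^{(\tau)})^{1/2}+2\sqrt{\tau/n'}$.

Given $\delta$, put $t=\lceil\ln(4/\delta)\rceil$. If $t>n$ the claimed bound is trivial. Otherwise, by~\eqref{e:sqrt}, except with probability $e^{-t}$ every $\tau$ satisfies
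\[
\big|\herr(g^{(\tau)})^{1/2}-\err(g^{(\tau)})^{1/2}\big|\le2\sqrt{\tau/n'}+2\sqrt{(t+1)/n'} .
\]
Hence $\err(\hat g)^{1/2}\le\err(g^{(t)})^{1/2}+8\sqrt{(t+1)/n'}$. Square this, insert~\eqref{e:fixed} for $g^{(t)}$, and use $\sqrt{\Delta t/n}\le\Delta$. We get $\err(\hat g)\le\err(f)+O(\Delta)$ with probability at least $1-4e^{-t}\ge1-\delta$. The learner does not depend on $f$, so we may take $f$ with $\err(f)\le\opt+1/n$. This gives~\eqref{e:main}. \qed

\section{Statistical learning from revealed preferences}

In this section $\epsilon,\delta\in(0,1/100]$ and $\eta\in[0,1]$. We make no assumption about ties.

\subsection{Linear}

\begin{theorem}\label{t:linear}
The sample complexity of learning linear utilities from revealed preferences is
\[
m[\widehat{\Hlin}](\epsilon,\delta,\eta)=\Theta\left(\frac{(\eta+\epsilon)(d+\ln(1/\delta))}{\epsilon^2}\right).
\]
It is attained by a learner that outputs a linear utility and knows none of $\epsilon,\delta,\eta$. If all purchases come from a linear utility, a polynomial-time learner needs only $O((d+\ln(1/\delta))/\epsilon)$ examples.
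\end{theorem}

The last sentence is an adaptation of~\cite{BHMZ} to the support vector machine of~\cite{BDMUV}. The new part of the theorem is the case $\eta>0$.

\begin{proof}
A linear buyer purchases the goods with $a_j>0$ in decreasing order of $a_j/p_j$, larger index first in case of a tie, until the money or these goods run out. So an affordable bundle $y$ is her demand at $(p,B)$ if and only if
\begin{itemize}
\item $a_i>0$ whenever $y_i>0$;
\item $a_j=0$ whenever $y_j<1$ and $\inner{p,y}<B$;
\item $a_i/p_i-a_j/p_j\ge0$ whenever $i\ne j$, $y_i>0$ and $y_j<1$, with strict inequality if $i<j$.
\end{itemize}
For an example $z=((p,B),y)$, let $C_z\subseteq\R^d_{\ge0}$ be the closed polyhedron obtained by replacing each strict condition ``$>0$'' on $a$ by ``$\ge1$''. Let $C_z=\emptyset$ if $y$ is not affordable. Every $a\in C_z$ predicts $z$ correctly. If a finite sample comes from a linear utility, then a large multiple of its coefficient vector lies in all the $C_z$.

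Let $A$ return the point of least norm in $\bigcap_zC_z$, or any fixed utility if there is none. This is a convex quadratic program with $O(d^2)$ constraints per example. It is solvable in time polynomial in the bit length of the sample.

We claim that $A$ has rate $d$. We may assume that the sample size $m$ is at least $2d$. Cut the sample into $2d$ blocks, each of length at least $m/(4d)$. By Lemma~\ref{l:helly}, the output of $A$ equals its output on the union of some $d$ blocks. It also lies in $C_z$ for each of the at least $m/4$ examples in the other blocks. For a fixed choice of $d$ blocks, an output of error above $\varepsilon$ passes this test with probability at most $e^{-\varepsilon m/4}$. With $\varepsilon=25(d+t)/m$, the union bound gives $4^de^{-6(d+t)}\le e^{-t}$, as claimed.

This proves the last sentence of the theorem. Theorem~\ref{t:reduction} now gives the upper bound, and its learner returns an output of $A$, which is a linear utility. The lower bound follows from Theorem~\ref{t:lower} and Lemma~\ref{l:shatter}; the DS dimension is finite by Lemma~\ref{l:convex}.
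\end{proof}

\subsection{Other classes of utility functions}

\begin{theorem}\label{t:other}
With all parameters unknown, and for every $\kappa\ge1$,
\begin{align*}
m[\widehat{\Hsplc}](\epsilon,\delta,\eta)&=\Theta\left(\frac{(\eta+\epsilon)(\kappa d+\ln(1/\delta))}{\epsilon^2}\right),\\
m[\widehat{\Hces}](\epsilon,\delta,\eta)&=\Theta\left(\frac{(\eta+\epsilon)(d+\ln(1/\delta))}{\epsilon^2}\right).
\end{align*}
\end{theorem}

\begin{proof}
Appendix~\ref{a:dims} shows that both classes are non-trivial, and that their Natarajan and DS dimensions are $\Theta(\kappa d)$ and $\Theta(d)$ respectively. Apply Theorem~\ref{t:lower}.
\end{proof}

\subsection{Extensions}

\paragraph{Linear classes, non-linear prices and indivisible goods.}
Consider predictors of the form $h_w(x)=\arg\max_y\inner{w,\Psi(x,y)}$ with $w\in\R^D$. Let $y$ range over any feasible set depending on $x$, and let ties be broken by any order that does not depend on $w$. Such a class has $\dDS=O(D)$ by Lemma~\ref{l:convex}. So $O((\eta+\epsilon)(D+\ln(1/\delta))/\epsilon^2)$ examples suffice for all the $D$-dimensional linear classes of~\cite{DS14,BDMUV}. This includes markets with non-linear prices or indivisible goods.

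\paragraph{Partial concepts.}
In a partial binary class of VC dimension $D\ge1$, replace the undefined value of each concept $h$ by a private label $\star_h$. As in Lemma~\ref{l:inside}, a pseudo-cube of dimension at least two then uses only the two binary labels, and so it is a full cube. Hence $\dDS\le D$, and Theorem~\ref{t:main} extends the bound of~\cite{Zou} to every noise level. For total binary classes, it gives another proof of the bound of~\cite{MQZ}.

\paragraph{Running time.}
One would like the efficiency in Theorem~\ref{t:linear} to extend to all $\eta$. The following reduction, modeled on one of Kanade and Steinke~\cite{KS} for sleeping experts, makes this unlikely. Its conclusion fails under the random $K$-SAT assumption of~\cite{DS16}.

\begin{theorem}\label{t:hard}
Suppose that, for arbitrary $P$, some learner for $\widehat{\Hlin}$ reaches error $\opt+\epsilon$ in polynomial time, with an efficiently evaluable predictor of any form. Then polynomial-size DNF formulas are PAC learnable in polynomial time.
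\end{theorem}

\begin{proof}
Kearns, Schapire and Sellie~\cite{KSS} proved that efficient agnostic learning of conjunctions, or equivalently of disjunctions, implies efficient PAC learning of DNF. So let $(u,c)\in\{0,1\}^k\times\{0,1\}$ be a random example for the disjunction problem.

Take one good for each of the $2k$ literals, and an extra good $0$. Good $0$ and the $k$ literals true under $u$ have price $1$. The other goods have price $2$, and the budget is $1$. If $c=1$, the label is the unit bundle $e_\ell$ for a uniformly random true literal $\ell$. If $c=0$, it is $(i/k)e_0$ for a uniformly random $i\in\{1,\dots,k\}$.

For a predictor $g$, put $\phi_g(u)=1$ if $g$ predicts $e_\ell$ for some literal $\ell$, and $\phi_g(u)=0$ otherwise. Then $1-\err(g)\le\Pr[\phi_g(u)=c]/k$.

For a disjunction $\phi$, put $a_0=2$, put $a_\ell=3$ for its literals, and put $a_\ell=1$ for the others. This buyer demands $e_\ell$ for a true literal $\ell$ if $\phi(u)=1$, and demands $e_0$ otherwise. Her demand function is thus correct with probability $\Pr[\phi(u)=c]/k$. Consequently, if $\err(g)\le\opt+\epsilon/k$, then $\phi_g$ is within $\epsilon$ of the best disjunction.
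\end{proof}

\appendix
\section*{Appendix}

\section{Multi-class learning background}\label{a:background}

\begin{theorem}[\cite{Pab26}, Corollary 1.1]\label{t:pab}
Every class of finite DS dimension, over any label set, has a learner with the following property. For every realizable distribution and all $\epsilon,\delta\in(0,1)$, it reaches error at most $\epsilon$ with probability at least $1-\delta$ from any $m\ge9.64(\dDS+\log(2/\delta))/\epsilon$ examples.
\end{theorem}

This learner is a deterministic vote of one-inclusion predictors, so it has rate $\max\{1,\dDS\}$.

\begin{theorem}[\cite{HL}]\label{t:hl}
If $V\subseteq\{1,\dots,k\}^q$ has Natarajan dimension at most $D$, where $1\le D\le q$, then $|V|\le\sum_{i\le D}\binom qi\binom k2^i\le(eqk^2/D)^D$.
\end{theorem}

\begin{lemma}\label{l:cube}
If $V$ is a pseudo-cube of dimension $q$ and $T$ is a set of coordinates, then the projection of $V$ to $T$ has at most $2^{|T|-q}|V|$ elements. In particular, $|V|\ge2^q$.
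\end{lemma}

\begin{proof}
Each non-empty fiber of the projection is a pseudo-cube of dimension $q-|T|$, so it suffices to prove the last claim. That follows by induction, since the first coordinate takes at least two values.
\end{proof}

\begin{lemma}\label{l:helly}
Let $C_1,\dots,C_m\subseteq\R^D$ be closed convex sets, and let $w$ be the point of least norm in their non-empty intersection. There is a set $T$ of at most $D$ indices such that $w$ is the point of least norm in $\bigcap_{i\in T'}C_i$ for every $T'\supseteq T$.
\end{lemma}

\begin{proof}
The $C_i$ and the open ball $\{u:\|u\|<\|w\|\}$ have no common point. By Helly's theorem, the same holds for at most $D+1$ of these sets, and the ball must be one of them. Let $T$ index the others. The claim follows because a closed convex set has a unique point of least norm.
\end{proof}

\paragraph{Concentration.}
A binomial variable of mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. One of mean at least $\mu$ falls below $\mu/2$ with probability at most $e^{-\mu/8}$. For a fixed set $F$ and $n$ examples, Bernstein's inequality gives $|\widehat P(F)-P(F)|\le\sqrt{2P(F)v/n}+2v/(3n)$ with probability at least $1-2e^{-v}$. On this event,
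\begin{align}
|\widehat P(F)-P(F)|&\le\theta P(F)+\frac{v}{\theta n}\qquad(0<\theta\le1/2),\label{e:linear}\\
\big|\widehat P(F)^{1/2}-P(F)^{1/2}\big|&\le2\sqrt{v/n}.\label{e:sqrt}
\end{align}

\section{The lower bound in Theorem~\ref{t:lower}}\label{a:lower}

The constructions are those of~\cite{DL,HMZ,CEH,LHJG}. We include them to cover every class and all parameters at once.

We use points $x_0,\dots,x_q$ and a finite set $V$ of restrictions of $\CH$ to them, in which every $v$ has a neighbor in each direction $1,\dots,q$. There are three choices:
\begin{enumerate}
\item[(a)] a pseudo-cube, with $q=\dDS-1$;
\item[(b)] a product of two-element sets with the label of $x_0$ fixed, with $q=\dN-1$;
\item[(c)] two hypotheses that agree at $x_0$ and differ at $x_1$, with $q=1$.
\end{enumerate}
We skip (a) or (b) if it has $q=0$, as the corresponding term is then dominated by the one from (c). Draw $v$ uniformly from $V$. Let $W$ be the fraction of $x_1,\dots,x_q$ on which the learner's output, after $m$ examples, differs from $v$.

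\paragraph{The realizable terms.}
Give each of $x_1,\dots,x_q$ mass $8\epsilon/q$, give $x_0$ the rest, and label by $v$. The learner fails if $W>1/8$. Each $x_i$ with $i\geq1$ is unseen with probability at least $e^{-16\epsilon m/q}$. Given the other coordinates of $v$, its label is uniform on at least two values. So $\E W\ge\frac12e^{-16\epsilon m/q}$.

In case (a), $m\le q/(32\epsilon)$ gives $\Pr[W>1/8]\ge\E W-1/8>\delta$. In case (c), $W\in\{0,1\}$, and success requires $\frac12e^{-16\epsilon m}\le\delta$. Together these give $m=\Omega((\dDS+\ln(1/\delta))/\epsilon)$.

\paragraph{The agnostic terms.}
We may assume $\eta\le1/2$, by monotonicity in $\eta$. We may also assume $\eta\ge16\epsilon$, since otherwise the realizable terms dominate. Put $\gamma=8\epsilon/\eta\le1/2$ and use (b) or (c). Give each of $x_1,\dots,x_q$ mass $2\eta/q$. Label $x_i$ by $v_i$ with probability $(1+\gamma)/2$, and by the other label otherwise. The point $x_0$ gets the remaining mass and its fixed label.

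Then $\opt=\eta(1-\gamma)\le\eta$, and the excess error is at least $2\eta\gamma W=16\epsilon W$. The sample distributions of two neighbors have Kullback--Leibler divergence
\[
\Lambda=m\cdot\frac{2\eta}q\cdot\gamma\ln\frac{1+\gamma}{1-\gamma}\le\frac{384\,m\epsilon^2}{\eta q}.
\]
By the Bretagnolle--Huber inequality~\cite{Tsy}, the two error probabilities of any test between them sum to at least $e^{-\Lambda}/2$. Hence $\E W\ge e^{-\Lambda}/4$.

In case (b), $\Lambda\le1/2$ gives $\Pr[W>1/16]\ge\E W-1/16>\delta$. In case (c), success requires $e^{-\Lambda}/4\le\delta$. Together these give $m=\Omega(\eta(\dN+\ln(1/\delta))/\epsilon^2)$. \qed

\section{Dimensions of demand classes}\label{a:dims}

\subsection{Convex classes}

Call $\{h_w:w\in W\}$, with $W\subseteq\R^D$, a \emph{$D$-dimensional convex class} if $\{w\in W:h_w(x)=y\}$ is convex for every $(x,y)$. Suppose that $W$ is convex, that $h_w(x)$ maximizes a function linear in $w$, and that ties are broken by an order independent of $w$. Then $h_w(x)=y$ is a system of weak and strict linear inequalities in $w$, so the class is convex.

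\begin{lemma}\label{l:count}
Let $V$ be a pseudo-cube of dimension $q$, and let $k\ge1$. Suppose every $v\in V$ can be decoded from a set $T$ of at most $k$ coordinates, the labels $v|_T$, and $3k$ further bits. Then $q=O(k)$.
\end{lemma}

\begin{proof}
Assume $q\ge k$. Counting descriptions with Lemma~\ref{l:cube} gives $|V|\le2^{3k}(eq/k)^k\,2^{k-q}|V|$. So $2^{q/k}\le16e\,q/k$, which bounds $q/k$.
\end{proof}

\begin{lemma}\label{l:convex}
Let $V$ be a finite set of restrictions of a $D$-dimensional convex class to $x_1,\dots,x_q$. Then every $v\in V$ can be decoded from a set $T$ of at most $D$ coordinates and the labels $v|_T$. Consequently, a union of at most $2^D$ such classes has DS dimension $O(D)$.
\end{lemma}

\begin{proof}
Fix a parameter $w_v$ for each $v\in V$, and let $C_{i,y}$ be the convex hull of $\{w_v:v_i=y\}$. This is a polytope on which $h_w(x_i)=y$. The point $w$ of least norm in $\bigcap_iC_{i,v_i}$ therefore determines $v$. By Lemma~\ref{l:helly}, $w$ is determined by at most $D$ of the pairs $(i,v_i)$. For a union, spend $D$ bits on naming a class that contains $v$, and apply Lemma~\ref{l:count}.
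\end{proof}

\subsection{SPLC functions}

\begin{lemma}
The DS dimension of $\widehat{\Hsplc}$ is $O(\kappa d)$.
\end{lemma}

\begin{proof}
Put $N=\kappa d$. Let $V$ be a pseudo-cube of demands on $q$ instances. Let $v\in V$ consist of the bundles $v_1,\dots,v_q$, and let $U\in\Hsplc$ produce it. We describe $v$ as in Lemma~\ref{l:count}.

Each $v_i$ has at most one coordinate in the interior of a segment of $U$. Indeed, if there were two, money could be moved between them in either direction. The cost would be unchanged and the utility would change linearly, hence not at all, by optimality. One of the two directions would then give a lexicographically smaller bundle.

Let $X_j$ consist of $0$, $1$ and the amounts of good $j$ in $v_1,\dots,v_q$. Let $\widetilde U_j$ be the piecewise-linear interpolation of $U_j$ on $X_j$, and let $\widetilde U=\sum_j\widetilde U_j$. By concavity, $\widetilde U\le U$, with equality at each $v_i$. So on the $i$-th instance the maximizers of $\widetilde U$ are among those of $U$ and include $v_i$. Thus $\widetilde U$ also produces $v$.

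An interior point of $X_j$ is a breakpoint of $\widetilde U_j$ only if $U_j$ has a breakpoint strictly between its two neighbors in $X_j$. Each breakpoint of $U_j$ accounts for at most two such points. So the set $\Lambda(v)$ of interior breakpoints of $\widetilde U$, written as pairs (good, amount), has at most $2N$ elements.

Choose a set $T_1$ of at most $2N$ indices whose bundles exhibit all pairs in $\Lambda(v)$. These bundles exhibit at most $N+|T_1|\le3N$ distinct pairs with amount in $(0,1)$, since all but one pair per bundle are breakpoints of $U$. Hence $\Lambda(v)$ can be decoded from $v|_{T_1}$ and $3N$ bits.

For a fixed $\Lambda$, the SPLC utilities with breakpoints in $\Lambda$ are linear in at most $3N$ slopes. Their demand functions form a $3N$-dimensional convex class. Apply Lemma~\ref{l:convex} to $\{v'\in V:\Lambda(v')=\Lambda(v)\}$. It shows that $v$ can be decoded from $\Lambda(v)$ and its labels on a set $T_2$ of at most $3N$ indices. Take $T=T_1\cup T_2$, and use $10N$ more bits to mark $T_1$ and $T_2$ within $T$. Lemma~\ref{l:count} applies with $k=5N$.
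\end{proof}

The next lemma extends the construction of~\cite{BDMUV} for $\kappa=1$.

\begin{lemma}\label{l:shatter}
The class $\widehat{\Hsplc}$ is non-trivial and has $\dN\ge\kappa(d-1)$. The classes $\widehat{\Hlin}$ and $\widehat{\Hces}$ are non-trivial and have $\dN\ge d-1$.
\end{lemma}

\begin{proof}
Let $U_d(y_d)=y_d$. Give each good $j<d$ exactly $\kappa$ segments of length $1/\kappa$. Let the $k$-th slope be either $2\cdot8^{-k}$ or $8^{-k}/2$, chosen freely for each $(j,k)$. Every choice is concave.

In the instance $(j,k)$, good $j$ has price $1$, good $d$ has price $8^k$, all other goods have price $8^{k+1}$, and the budget is $k/\kappa$. The buyer first buys $k-1$ segments of good $j$. She spends the remaining $1/\kappa$ on the $k$-th segment if it has the larger slope, and on good $d$ otherwise. So these $\kappa(d-1)$ instances are shattered.

All these buyers agree on an instance in which everything is affordable, which gives non-triviality. For $\kappa=1$ the utilities lie in both $\Hlin$ and $\Hces$.
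\end{proof}

\subsection{CES functions}

\begin{lemma}
The DS dimension of $\widehat{\Hces}$ is $O(d)$.
\end{lemma}

\begin{proof}
The demands with $\rho=1$ lie in a $d$-dimensional convex class. For $\rho<1$, fix the support $S=\{j:a_j>0\}$, and put $\sigma=1/(1-\rho)$ and $u_j=\sigma\ln a_j$. The buyer buys nothing outside $S$. On $S$ she maximizes the strictly concave, increasing function $\sum_{j\in S}a_jy_j^\rho/\rho$. We also allow $\sigma=1$, with objective $\sum_{j\in S}a_j\ln y_j$, which only enlarges the class.

If $\sum_{j\in S}p_j\le B$, she buys all of $S$, whatever the parameters. Otherwise, by the KKT conditions, a bundle $y$ with support $S$ is her demand if and only if $\inner{p,y}=B$ and, for some $\nu\in\R$,
\[
\ln y_j=\min\{0,\ u_j-\sigma\ln p_j-\nu\}\qquad\text{for all }j\in S .
\]
For fixed $(p,B)$ and $y$, these are linear equations and inequalities in $(u,\sigma,\nu)$. The admissible $(u,\sigma)$ with $\sigma>0$ thus form a convex set. So $\widehat{\Hces}$ is contained in a union of $2^d$ convex classes of dimension at most $d+1$, and Lemma~\ref{l:convex} applies.
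\end{proof}

\end{document}
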